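\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{reduction}[thm]{Reduction}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fc}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}
\title[Arithmetic derivatives]{Arithmetic derivatives and Vojta's tautological conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
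\subjclass[2020]{Primary 11J97, 11G50. Secondary 11H06, 14G40, 32M25}

\begin{abstract}
Vojta's Tautological Conjecture predicts that an algebraic point on a variety over a number field has a ``derivative'': a nondegenerate tangent direction whose height is bounded in terms of the truncated counting function and the discriminant. We deduce this conjecture, in all dimensions and over all number fields, from the most basic case of Vojta's height inequality, namely $h_K\le\eps h+O(1)$ for rational points over $\Q$. We also show that this inequality is equivalent to the existence of small arithmetic derivatives, in the sense of Pasten, that are additive on any prescribed system of polynomial equations.
\end{abstract}

\maketitle

\section{Introduction}

Height inequalities over function fields are usually obtained by differentiating a point. A point over a number field has no derivative, but Vojta \cite[\S30]{V11} has conjectured that it always has a tangent direction which behaves like one. This is his \emph{Tautological Conjecture}, the arithmetic counterpart of McQuillan's tautological inequality \cite{McQ}. We deduce it from the following statement, which is Vojta's Main Conjecture \cite{V87} for the field $\Q$ and the empty divisor.

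\begin{itemize}
\item[(V)] \emph{Let $Y$ be a smooth projective variety over $\Q$, let $A$ be ample on $Y$, and let $\eps>0$. Then $h_{K_Y}(P)\le\eps h_A(P)+O(1)$ for all $P\in Y(\Q)$ outside a proper Zariski closed subset.}
\end{itemize}

\begin{thm}[Tautological Conjecture]\label{thm:taut}
Assume \textup{(V)}. Let $X$ be a smooth projective variety of positive dimension over a number field, $D$ a normal crossings divisor, and $A$ an ample divisor. Let $r\ge1$ and $\eps>0$, and let $g_i\colon X\dashrightarrow W_i$ $(1\le i\le\nu)$ be rational maps. Then there are finite sets $\Sigma_i\subset W_i$ of closed points with the following property. Above every closed point $x\in X\setminus D$ of degree at most $r$ there is a point $x'\in\PP(\Omega_X(\log D))$, with the same residue field, such that
\begin{itemize}
\item[(i)] $h_{\cO(1)}(x')\le N^{(1)}(D,x)+d(x)+\eps h_A(x)+O(1)$;
\item[(ii)] whenever $g_i$ is defined at $x$ and $g_i(x)\notin\Sigma_i$, the tangent line $x'$ is not contained in the kernel of $dg_i$.
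\end{itemize}
\end{thm}

Here $N^{(1)}$ is the truncated counting function and $d$ is the logarithmic discriminant; see Section~\ref{sec:prelim}.

For rational points the derivatives can be given an explicit form. Let $\psi$ be an integer-valued function on the primes, with finite support. Following Pasten \cite{Pa}, put
\[
\partial_\psi a=a\sum_p\frac{\ord_p(a)}{p}\,\psi(p)\qquad(a\in\Q^\times).
\]
This map satisfies the Leibniz rule. We measure its size by $\|\psi\|=\max_p|\psi(p)|/p$. For $a\in(\Q^\times)^N$ let $\partial_\psi a=(\partial_\psi a_1,\dots,\partial_\psi a_N)$, and let $H(a)$ be the product of the multiplicative heights of the $a_i$. If $a$ lies on a subvariety $X\subset\Gm^N$, then $\partial_\psi a\in T_aX$ means that $\partial_\psi$ is additive on the equations of $X$: one has $\sum c_\mu\partial_\psi(a^\mu)=0$ whenever $\sum c_\mu x^\mu$ vanishes on $X$.

\begin{thm}\label{thm:der}
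Statement \textup{(V)} is equivalent to the following one.
\begin{itemize}
\item[(D)] Let $X\subset\Gm^N$ be a closed subvariety over $\Q$ and let $\eps>0$. There is a proper closed subset $Z\subset X$ such that, for every $a\in(X\setminus Z)(\Q)$ with multiplicatively independent coordinates, $T_aX$ is spanned by vectors $\partial_\psi a$ with $\|\psi\|\le H(a)^\eps$.
\end{itemize}
\end{thm}

A proof of Vojta's conjecture has recently been announced in \cite{OAI}. We have not been able to consult that preprint, so we keep (V) as an explicit hypothesis. Any proof of (V) makes Theorem~\ref{thm:taut} and statement (D) unconditional. We do not treat the function field version of the Tautological Conjecture, and we do not know whether the conclusion of Theorem~\ref{thm:taut} implies (V).

The idea of requiring additivity on only finitely many equations is due to Pheidas. Pasten \cite{Pa} carried it out for the single equation $a+b=c$. He showed that the existence of suitably small derivatives, measured by $\max|\psi(p)|$, is equivalent to the $abc$ conjecture up to the choice of exponents. Theorem~\ref{thm:der} treats arbitrary systems of equations, and with our weighted norm there is no loss in the exponents. The analogy between derivatives and successive minima goes back to \cite[Chapter~6]{V87}. More recently, estimates for logarithmic derivatives along formal derivations have been drawn from Vojta's inequality in \cite[\S7]{Tor}.

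On a curve, the Tautological Conjecture is just the truncated height inequality of \cite{V98}. In higher dimension such an inequality controls only the \emph{product} of the successive minima of a tangent lattice. This yields one short vector but says nothing about its direction, whereas (ii) and (D) require short vectors in enough directions. Our main step is to bound the \emph{last} minimum (Proposition~\ref{prop:lattice}). A failure of this bound produces a foliation of positive slope, possibly of rank zero, on an auxiliary variety. The foliation is algebraic by a theorem of Campana and P\u aun \cite{CP}, and the truncated height inequality fails on its space of leaves. To pass to algebraic points we use integral bases at the finite places. At the infinite places we use the comparison of logarithmic differentials due to Parusi\'nski \cite{Par} and to Reichstein and Youssin \cite{RY}.

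Three further ideas are borrowed. Slopes of tangent lattices of rational points were studied by Peyre \cite{Pe}. The curve class that we attach to a sequence of points is the analogue of the class attached to an entire curve in \cite{McQ}. Sorting primes by multiplicity in order to create new coordinates is the device by which Vojta \cite{V00} derived the $abc$ conjecture from his Main Conjecture.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Notational conventions}
A variety is an integral separated scheme of finite type over $\Q$. A variety over a number field is regarded as a variety over $\Q$; this does not change its sheaf of differentials. Points are closed points. The degree of $x$ is $[\Q(x):\Q]$, and $T_xX$ is a vector space over $\Q(x)$. We write $\dlog g=dg/g$.

Let $L$ be a number field. We denote its ring of integers by $\cO_L$ and its different by $\fd$. For a place $w$ of $L$ above a place $v$ of $\Q$, the absolute value $|\cdot|_w$ extends $|\cdot|_v$, and $n_w=[L_w:\Q_v]/[L:\Q]$. For $t\in L^\times$, the ideal $\rad(t)$ is the product of the primes at which $t$ is not a unit; we say that these primes \emph{occur} in $t$. Heights are absolute. For a tuple $a$ we put $h(a)=\sum h(a_i)$ and $H(a)=e^{h(a)}$. If $L=\Q(x)$, then
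\[
d(x)=\frac{\log|\Disc L|}{[L:\Q]},\qquad
N^{(1)}(D,x)=\frac1{[L:\Q]}\sum_\fp\log\Nm\fp,
\]
where $\fp$ runs over the primes of $L$ at which $x$ meets $D$ on a fixed model. Changing the model, or omitting the primes above a finite set, changes $N^{(1)}$ by $O(1)$. Normalizing relative to a number field instead of $\Q$ does not affect Theorem~\ref{thm:taut}.

\subsection*{Norms and charts}
The symbol $C_v$ stands for a family of constants $\ge1$, indexed by the places of $\Q$ and equal to $1$ for almost all $v$. The family may change from line to line, but it never depends on the point under consideration.

A vector bundle on a projective variety extends to a vector bundle on a suitable projective model over $\Z$. Together with a Hermitian metric, this defines norms $\|\cdot\|_w$ on its fibers. Other choices change these norms by factors at most $C_v$, and a homomorphism of bundles has norm at most $C_v$. If $M$ is a line bundle and $\sigma$ is a nonzero vector in its fiber at $x$, then
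\begin{equation}\label{eq:height}
h_M(x)=-\sum_wn_w\log\|\sigma\|_w+O(1).
\end{equation}
For $t\in\Q^\times$ put $\langle t\rangle_v=\max(|t|_v,|t|_v^{-1})$, so that $\prod_v\langle t\rangle_v=H(t)^2$. If $Y$ is smooth and projective and $g\colon Y\to\PP^1$ is a morphism, then pulling back from $\PP^1$ gives
\begin{equation}\label{eq:dlog}
\|\dlog g\|_v\le C_v\langle g(P)\rangle_v
\end{equation}
at every $P\in Y(\Q)$ with $g(P)\ne0,\infty$.

A \emph{log pair} $(Y,B)$ consists of a smooth projective variety of dimension $n>0$ and a simple normal crossings divisor, possibly empty. A \emph{chart} is an open set $U$ with regular functions $t_1,\dots,t_n$ such that the $dt_i$ form a basis of $\Omega_U$ and $B\cap U=\{t_1\cdots t_s=0\}$. The forms
\[
\theta_i=\dlog t_i\quad(i\le s),\qquad\theta_i=dt_i\quad(i>s)
\]
are then a basis of $\Omega_Y(\log B)$ on $U$. Fix a finite cover of $Y$ by charts.

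\begin{lem}\label{lem:chart}
Fix $r\ge1$. There is a finite set $S_0$ of primes such that, for every point $x\notin B$ of degree at most $r$ and every place $w\mid v$ of $\Q(x)$, some chart containing $x$ has the following properties.
\begin{itemize}
\item[(a)] One has $|t_i(x)|_w\le C_v$ for all $i$. Up to a factor $C_v$, the norm $\|\cdot\|_w$ on the fiber of $\Omega_Y(\log B)$ is the maximum norm in the basis $\theta_1,\dots,\theta_n$.
\item[(b)] If $v$ is a prime outside $S_0$, then $C_v=1$ in \textup{(a)}, and $x$ meets $B$ at $w$ if and only if $|t_1\cdots t_s(x)|_w<1$.
\end{itemize}
\end{lem}

\begin{proof}
After inverting finitely many primes, the charts spread out to a cover of the model, and we take a chart containing the reduction of $x$. For each remaining $v$ there are finitely many extensions $F/\Q_v$ of degree at most $r$. Each $Y(F)$ is a finite union of compact sets, each contained in a chart.
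\end{proof}

A \emph{coordinate list} for $(Y,B)$ is a tuple $f=(f_1,\dots,f_N)$ of nonzero rational functions which generates $\Q(Y)$ and includes the $t_i$ of all the charts. It maps $Y$ birationally to a closed subvariety of $\Gm^N$.

\subsection*{Generic sequences}
A sequence of points of $X$ is \emph{generic} if its terms eventually leave every proper closed subset. Since $X$ has countably many closed subsets, every Zariski dense set of points contains a generic sequence. We usually suppress the index, and say that a property holds \emph{eventually} if it holds for all but finitely many terms. To prove such an assertion, it suffices to show that every subsequence has a further subsequence on which it holds. We shall therefore pass to subsequences freely.

Suppose that $\dim X>0$. Along a generic sequence of bounded degree, ample heights tend to infinity by Northcott's theorem. Under a rational map, an ample height of the image is $O(h+1)$ on a dense open set, where $h$ is an ample height on the source. Hence the symbols $O(h)$ and $o(h)$ along the sequence do not depend on the birational model or on the ample class.

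\begin{lem}\label{lem:generic}
Let $W\to X$ be a morphism of varieties, and consider a sequence of points of $W$ whose image is generic in $X$. Then some subsequence is generic in a closed subvariety $X'\subset W$ dominating $X$. Every regular function on $W$ that vanishes on the sequence vanishes on $X'$, and $X'\to X$ is eventually smooth at the terms of the subsequence.
\end{lem}

\begin{proof}
Take for $X'$ a minimal closed subset containing infinitely many terms, and keep these terms. By minimality $X'$ is irreducible and the subsequence is generic, hence dense, in it. The last assertion is generic smoothness.
\end{proof}

We shall mostly apply the lemma with $W=X\times\mathbb A^M$. It then allows us to adjoin to each term $x$ a fixed number of elements of $\Q(x)$ as new coordinates. We use the same letter for such an element and for the corresponding function on $X'$. Any fixed algebraic identity among these elements holds on $X'$, and so it may be differentiated.

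\subsection*{Auxiliary coordinates}
The next lemma concentrates the poles of the forms $\dlog a_i$ in one direction at each prime, and nearly removes them at infinity.

\begin{lem}\label{lem:aux}
Let $(a)$ be a generic sequence of rational points on a subvariety $X\subset\Gm^N$ of positive dimension, and let $m\ge2$. For each term, let $S$ be a set of primes, each of which occurs in some $a_i$.

After passing to a subsequence, there exist a smooth projective variety $Y$, a dominant rational map $Y\dashrightarrow X$, and a generic sequence $(P)$ in $Y(\Q)$ above $(a)$, of height $O(h(a))$, such that each $a_i$ defines a morphism $Y\to\PP^1$. Moreover, for each term there are numbers $\rho_v\ge1$, with $\rho_p$ a power of $p$ and
\[
\prod_v\rho_v\le H(a)^{8/m},
\]
for which the following estimates hold at $P$.
\begin{itemize}
\item[(a)] $\|\dlog a_i\|_\infty\le C_\infty\rho_\infty$ for all $i$.
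\item[(b)] For each $p\in S$ there is a covector $\tau_p$ such that
\[
\|\tau_p\|_p\le C_p\,p,\qquad\|\dlog a_i-\ord_p(a_i)\tau_p\|_p\le C_p\rho_p\quad\text{for all }i.
\]
\item[(c)] There is a fixed rational form $\eta$ on $Y$, of degree $\dim Y-\dim X$, whose product with a nonzero top form on $X$ is nonzero, such that
\begin{gather*}
\|\eta\|_\infty\le C_\infty\rho_\infty^2,\qquad\|\eta\|_p\le C_p\rho_p\quad(p\notin S),\\
\max(\|\eta\|_p,\|\tau_p\wedge\eta\|_p)\le C_p\,p\,\rho_p\quad(p\in S).
\end{gather*}
\end{itemize}
\end{lem}

\begin{proof}
For $p\in S$ write $\ord_p(a_i)=mk_i(p)+e_i(p)$, where $k_i(p)$ is $\ord_p(a_i)/m$ rounded toward zero. The vector $e(p)$ lies in the fixed finite set $I=\{1-m,\dots,m-1\}^N$. Put
\[
x_e=\prod_{p\in S,\ e(p)=e}p\quad(e\in I),\qquad
y_i=\prod_{p\in S}p^{k_i(p)},
\]
and define $c_i$ by
\begin{equation}\label{eq:factor}
a_i=c_i\,y_i^m\prod_{e\in I}x_e^{e_i}.
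\end{equation}
Then $c_i$ is a unit at every $p\in S$. Next, for each $g$ among the $a_i$ and the $x_e$, write
\begin{equation}\label{eq:arch}
g=u_gz_g^m,
\end{equation}
where $z_g$ is the power of $2$ whose exponent is $(\log_2|g|)/m$ rounded toward zero. Then $\langle u_g\rangle_\infty\le2^m$.

All these numbers have height $O(h(a))$. Adjoin them as coordinates by Lemma~\ref{lem:generic}, and let $Y$ be a resolution of the closure of the resulting variety in a product of projective lines. The sequence eventually lifts to $Y(\Q)$, and \eqref{eq:dlog} applies to every coordinate. Set
\[
\rho_v=\prod_i\langle y_i\rangle_v\prod_g\langle z_g\rangle_v .
\]
We have $H(y_i)\le H(a_i)^{1/m}$, $H(z_g)\le H(g)^{1/m}$ and $\prod_ex_e\le H(a)^2$. This gives the bound for $\prod\rho_v$.

Differentiating \eqref{eq:arch} and using \eqref{eq:dlog}, we obtain
\begin{equation}\label{eq:archbound}
\|\dlog g\|_\infty\le C_\infty\langle z_g\rangle_\infty,
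\end{equation}
which implies (a).

For $p\in S$ let $\tau_p=\dlog x_{e(p)}$. By \eqref{eq:dlog}, $\|\tau_p\|_p\le C_pp$, while the other forms $\dlog x_e$ and the forms $\dlog c_i$ have norm at most $C_p$. Hence \eqref{eq:factor} gives
\[
\|\dlog a_i-e_i(p)\tau_p\|_p\le C_p\langle y_i\rangle_p\le C_p\rho_p .
\]
If $e_i(p)\ne\ord_p(a_i)$, then $k_i(p)\ne0$ and $\rho_p\ge p$. So we may replace $e_i(p)$ by $\ord_p(a_i)$ in the bound by $C_p\rho_p$. This proves (b).

The functions $x_e,y_i,z_g$ generate $\Q(Y)$ over $\Q(X)$. Choose a transcendence basis among them, and let $\eta$ be the exterior product of the logarithmic differentials of its members. The factors coming from the $y_i$ and $z_g$ contribute at most $C_v\rho_v$ to $\|\eta\|_v$. Those coming from the $x_e$ contribute at most $C_\infty\rho_\infty$ at infinity, by \eqref{eq:archbound}. At a prime $p$, each $\dlog x_e$ has norm at most $C_p$, except for $\tau_p$ when $p\in S$. Since $\tau_p\wedge\tau_p=0$, part (c) follows.
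\end{proof}

\subsection*{Integral bases}

\begin{lem}\label{lem:basis}
Let $a\in\Gm^N$ be a point of degree $r$, and let $L=\Q(a)$. With constants depending only on $r$ and $N$, the following hold.
\begin{itemize}
\item[(a)] $\cO_L$ has a $\Z$-basis $\omega_1,\dots,\omega_r$ of height $O(h(a)+1)$.
\item[(b)] The coordinates of any $\beta\in\cO_L$ in this basis have height $O(h(\beta)+h(a)+1)$.
\item[(c)] Every nonzero ideal $\mathfrak a\subset\cO_L$ has a $\Z$-basis of height $O(\log\Nm\mathfrak a+h(a)+1)$.
\end{itemize}
\end{lem}

\begin{proof}
Some linear combination of the $a_i$ with bounded integer coefficients generates $L$. Multiplying it by the leading coefficient of its minimal polynomial, we get an integral generator of height $O(h(a)+1)$. Therefore $\log|\Disc L|=O(h(a)+1)$. For the maximum norm on the conjugates, all successive minima of $\cO_L$ are at least $1$, so Minkowski's second theorem gives (a). Part (b) follows from Cramer's rule. For (c), take the basis in Hermite normal form; its coordinates lie between $0$ and $\Nm\mathfrak a$.
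\end{proof}

\subsection*{Logarithmic differentials on finite covers}

\begin{thm}[{\cite[Proposition~3.1]{RY}}]\label{thm:RY}
Let $X'\to X_0$ be a dominant, generically finite morphism of varieties, and let $f\in\Q(X')^\times$. There are $\varphi_1,\dots,\varphi_q\in\Q(X_0)^\times$, a constant $K$, and a dense open set $U\subset X'$ such that
\[
|\dlog f(\xi)|\le K\max_k|\dlog\varphi_k(\xi)|
\]
for every tangent vector $\xi$ at a point of $U(\C)$.
\end{thm}

In \cite{RY} this is stated for a projective variety with a faithful action of a finite group, the $\varphi_k$ being invariant functions. The form above follows by applying it to the normalization of a projective model of $X_0$ in a Galois closure of $\Q(X')$. It is important for us that the $\varphi_k$ are defined over $\Q$.

\section{Reduction to a bound for subsheaves of the cotangent bundle}\label{sec:red}

We assume (V) throughout this section. The \emph{logarithmic coordinates} of a tangent vector $\xi$ at a point $a\in\Gm^N$ are the numbers $\ell_i=\dlog a_i(\xi)$. We first recast Theorem~\ref{thm:taut} as a lemma on the logarithmic derivative for algebraic numbers.

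\begin{prop}\label{prop:alg}
Let $(a)$ be a generic sequence of points of degree $r$ on a subvariety $X\subset\Gm^N$ of positive dimension, and let $\eps>0$. Then, eventually, $T_aX$ is spanned by vectors whose logarithmic coordinates satisfy
\[
\ell_i\in\fd^{-1}\rad(a_i)^{-1},\qquad|\ell_i|_w\le H(a)^\eps\quad\text{for all }w\mid\infty .
\]
\end{prop}

\begin{reduction}\label{red:taut}
\emph{Proposition~\ref{prop:alg} $\Longrightarrow$ Theorem~\ref{thm:taut}.}

\smallskip
Let $(Y,B)$ be a log pair of dimension $n$, with an ample height $h$. For a nonzero tangent vector $\xi$ at a point outside $B$, put $\lambda(\xi)=\sum_wn_w\log\|\xi\|_w$, the norms being those of $T_Y(-\log B)$. By \eqref{eq:height}, this is the height of the line through $\xi$ with respect to $\cO(1)$, up to $O(1)$.

We claim that every point $y$ of degree at most $r$, outside a proper closed subset, has the following property: given any $\nu$ proper subspaces of $T_yY$, there is a vector $\xi\ne0$ outside all of them such that
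\begin{equation}\label{eq:claim}
\lambda(\xi)\le N^{(1)}(B,y)+d(y)+\eps h(y).
\end{equation}
Otherwise there is a generic sequence $(y)$ of points of constant degree without this property. Let $f$ be a coordinate list and $a=f(y)$. Eventually $f$ is a local isomorphism at $y$. Proposition~\ref{prop:alg}, with a small exponent $\delta$, gives a basis $\xi_1,\dots,\xi_n$ of $T_yY$. A proper subspace contains $\sum_kq^{k-1}\xi_k$ for at most $n-1$ values of $q$. So for some integer $q$ with $1\le q\le\nu n+1$, this vector $\xi$ avoids the given subspaces. It satisfies the same bounds as the $\xi_k$, up to a constant factor at the infinite places.

We estimate $\|\xi\|_w$ in a chart given by Lemma~\ref{lem:chart}. Let $w$ correspond to a prime $\fp$ not above $S_0$. Then $|\dlog t_i(\xi)|_w\le|\fd|_w^{-1}$ if $t_i(y)$ is a unit, and $|\dlog t_i(\xi)|_w\le|\fd\fp|_w^{-1}$ otherwise. In both cases $|dt_i(\xi)|_w\le|\fd|_w^{-1}$, since $t_i(y)$ is integral. Thus $\|\xi\|_w\le|\fd\fp|_w^{-1}$, and $\fp$ can be omitted unless $y$ meets $B$ at $w$. Above $S_0$ we get $\|\xi\|_w\ll|\fd|_w^{-1}$, and at infinity $\|\xi\|_w\ll H(a)^\delta$. Summing over $w$ gives
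\[
\lambda(\xi)\le N^{(1)}(B,y)+d(y)+\delta h(a)+O(1).
\]
For small $\delta$ this eventually implies \eqref{eq:claim}, a contradiction. The claim is proved.

We now prove the assertion of Theorem~\ref{thm:taut} for the points of each closed subset $Z\subset X$, by Noetherian induction. We may assume that $Z$ is irreducible and not contained in $D$, and it suffices to treat a dense open subset of $Z$. If $Z$ is a point, we put its images into the $\Sigma_i$ and choose any tangent line.

Otherwise, take a resolution $\mu\colon Y\to Z$ such that $B=\mu^{-1}(D)_{\rm red}$ has simple normal crossings. Its differential maps $T_Y(-\log B)$ to $\mu^*T_X(-\log D)$. Let $x=\mu(y)$, where $\mu$ is a local isomorphism onto $Z$ at $y$. A nonzero $\xi\in T_yY$ then defines a point $x'$ with $h_{\cO(1)}(x')\le\lambda(\xi)+O(1)$. On a dense open set we also have $h(y)=O(|h_A(x)|+1)$ and $N^{(1)}(B,y)=N^{(1)}(D,x)+O(1)$.

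Consider a map $g_i$ whose domain meets $Z$. If it sends $Z$ to a point, we put that point into $\Sigma_i$. If not, the kernel of $d(g_i\circ\mu)$ is a proper subspace of $T_yY$ on a dense open set. The claim, applied to these kernels with a smaller $\eps$, gives (i) and (ii).
\qed
\end{reduction}

For rational points we shall prove a finer statement. If $a\in(\Q^\times)^N$, let $\ord_p(a)\in\Z^N$ be the vector of valuations, and put
\[
\Lambda(a)=\Z^N+\sum_p\Z\,\frac{\ord_p(a)}p\ \subset\ \Q^N .
\]

\begin{prop}\label{prop:rat}
Let $(a)$ be a generic sequence of rational points on a subvariety $X\subset\Gm^N$ of positive dimension, and let $\eps>0$. Then, eventually, $T_aX$ is spanned by vectors whose logarithmic coordinates satisfy $\ell\in\Lambda(a)$ and $\max_i|\ell_i|\le H(a)^\eps$.
\end{prop}

\begin{reduction}\label{red:alg}
\emph{Proposition~\ref{prop:rat} $\Longrightarrow$ Proposition~\ref{prop:alg}.}

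\smallskip
We encode $a$ by a tuple of rational integers, differentiate these, and then solve for the derivative of $a$. Fix an integer $m>4r/\eps$, put $L=\Q(a)$, and let
\[
\fc_i=\prod_\fp\fp^{\lfloor|\ord_\fp a_i|/m\rfloor},\qquad
R=\prod_i\Nm\fc_i\le H(a)^{2r/m}.
\]
All bases below are chosen as in Lemma~\ref{lem:basis}. We form three lists.
\begin{itemize}
\item The list $\Gamma$ contains, for each $i$, the number $a_i$, the members $\pi$ of a $\Z$-basis of $\rad(a_i)$, the members $\kappa$ of a $\Z$-basis of $\fc_i$, and all numbers $a_i(\pi^e\kappa^m)^{\pm1}$ with $0\le e<m$.
\item The list $\Delta$ contains, for each $\gamma\in\Gamma$, the members $\beta$ of a $\Z$-basis of the ideal $\cO_L\cap\gamma^{-1}\cO_L$, together with the products $\beta\gamma$. Its entries lie in $\cO_L$.
\item The list $b$ consists of the integer coordinates, in the basis $\omega_1,\dots,\omega_r$, of the entries of $\Delta$ and of the products $\omega_k\omega_l$.
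\end{itemize}
The lists have fixed length, and their entries have height $O(h(a))$. Adjoin $\omega,\Gamma,\Delta,b$ as coordinates by Lemma~\ref{lem:generic}. We obtain a generic sequence on a variety $X'$ dominating $X$. Let $X_0$ be the closure of the projection of $X'$ to the coordinates $b$. Then $(b)$ is a generic sequence of \emph{rational} points on $X_0$.

The map $X'\to X_0$ is generically finite. Indeed, each $\omega_k$ is a root of the characteristic polynomial of its multiplication matrix, whose entries belong to $b$. The entries of $\Delta$ are polynomials in $\omega$ and $b$, and those of $\Gamma$ are quotients of entries of $\Delta$. In particular $\dim X_0>0$.

Apply Theorem~\ref{thm:RY} to each of the functions $a_i$ on $X'$. The resulting functions $\varphi_k$, together with those coordinates of $X_0$ that do not vanish identically, map $X_0$ birationally to a subvariety of a torus. The images of the points $b$ have height $O(h(a))$. We apply Proposition~\ref{prop:rat} to them with a sufficiently small exponent. Eventually this gives a basis of $T_bX_0$ consisting of vectors $\xi$ such that
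\begin{equation}\label{eq:xi}
\xi(b_l)\in\Z\quad\text{for all }l,\qquad
|\dlog\varphi_k(\xi)|\le H(a)^{\eps/4}\quad\text{for all }k.
\end{equation}
The first condition holds because, when $b_l\ne0$, the denominator of $\xi(b_l)/b_l$ divides the radical of the integer $b_l$.

Eventually $X'\to X_0$ is \'etale at our points. So these vectors form an $L$-basis of the tangent space of $X'$, and their images span $T_aX$. Let $\xi$ be one of them, and let $\ell_i=\xi(a_i)/a_i$. Theorem~\ref{thm:RY}, used at each complex embedding of $L$, gives
\begin{equation}\label{eq:inf}
|\ell_i|_w\ll H(a)^{\eps/4}\qquad(w\mid\infty).
\end{equation}

We turn to the finite places. Define a $\Z$-linear map $\cO_L\to L/\cO_L$ by $\omega_k\mapsto\xi(\omega_k)$. Differentiating the multiplication table and using \eqref{eq:xi}, we see that this map is a derivation. Since $\fd$ annihilates $\Omega_{\cO_L/\Z}$, it follows that $\xi(\omega_k)\in\fd^{-1}$. By \eqref{eq:xi} again, $\xi$ takes every entry of $\Delta$ into $\fd^{-1}$.

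Let $\fp$ be a prime, with local ring $\cO_\fp$, and suppose that $\gamma\in\Gamma$ lies in $\cO_\fp$. The ideal $\cO_L\cap\gamma^{-1}\cO_L$ is prime to $\fp$, so some member $\beta$ of its basis is a unit at $\fp$. Therefore
\begin{equation}\label{eq:int}
\xi(\gamma)=\beta^{-1}\bigl(\xi(\beta\gamma)-\gamma\,\xi(\beta)\bigr)\in\fd^{-1}\cO_\fp .
\end{equation}
If $a_i$ is a unit at $\fp$, this shows that $\ell_i\in\fd^{-1}\cO_\fp$. Otherwise write $\ord_\fp a_i=\pm(mk+e)$, with $k=\ord_\fp\fc_i$ and $0\le e<m$. The chosen bases contain elements $\pi$ and $\kappa$ with $\ord_\fp\pi=1$ and $\ord_\fp\kappa=k$. Then $\gamma=a_i(\pi^e\kappa^m)^{\mp1}$ is a unit at $\fp$, and \eqref{eq:int} gives
\[
\ell_i=\frac{\xi(\gamma)}\gamma\pm\Bigl(e\,\frac{\xi(\pi)}\pi+m\,\frac{\xi(\kappa)}\kappa\Bigr)
\in\fd^{-1}\fp^{-\max(1,k)}\cO_\fp .
\]
Since $R\in\fc_i$, we conclude that $R\ell_i\in\fd^{-1}\rad(a_i)^{-1}$. By \eqref{eq:inf} and the choice of $m$, the vectors $R\xi$ eventually satisfy all the conditions of Proposition~\ref{prop:alg}.
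\qed
\end{reduction}

\begin{reduction}\label{red:psi}
\emph{Proposition~\ref{prop:rat} $\Longrightarrow$ statement \textup{(D)}.}

\smallskip
If (D) fails, then $\dim X>0$ and there is a generic sequence $(a)$ of counterexamples with multiplicatively independent coordinates. Let $\ell$ be one of the vectors given by Proposition~\ref{prop:rat} for the exponent $\eps/2$. Write
\[
\ell=t+\sum_p\psi_0(p)\frac{\ord_p(a)}p,\qquad t\in\Z^N,\quad0\le\psi_0(p)<p,
\]
the sum being over the primes occurring in $a$. Since $\sum_{p,i}|\ord_p(a_i)|=O(h(a))$, the entries of $t$ are $O(H(a)^{\eps/2})$.

By independence, there are $N$ primes whose vectors $\ord_p(a)$ have a determinant $J\ne0$. All minors of this matrix are $O(h(a)^N)$. By Cramer's rule, $Jt=\sum k_p\ord_p(a)$ with integers $k_p=O(h(a)^NH(a)^{\eps/2})$ supported on these primes. Put $\psi(p)=J\psi_0(p)+pk_p$. Then $\partial_\psi a$ has logarithmic coordinates $J\ell$, and eventually $\|\psi\|\le H(a)^\eps$. These vectors span $T_aX$, a contradiction.
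\qed
\end{reduction}

The logarithmic structure can now be removed as well.

\begin{prop}\label{prop:lattice}
Let $(P)$ be a generic sequence of rational points on a smooth projective variety $Y$ of positive dimension. Let $h$ be an ample height and $\delta>0$. Then, eventually, $T_PY$ has a basis of vectors $\xi$ with $\|\xi\|_p\le1$ for all primes $p$ and $\|\xi\|_\infty\le e^{\delta h(P)}$.
\end{prop}

\begin{reduction}\label{red:rat}
\emph{Proposition~\ref{prop:lattice} $\Longrightarrow$ Proposition~\ref{prop:rat}.}

\smallskip
Apply Lemma~\ref{lem:aux} with $m>16/\eps$, taking for $S$ all the primes that occur in $a$. Since $h(P)=O(h(a))$, Proposition~\ref{prop:lattice} gives a basis of $T_PY$ consisting of vectors with $\|\xi\|_p\le1$ and $\|\xi\|_\infty\le H(a)^{\eps/4}$. Their images eventually span $T_aX$.

Choose one family $C_p$, consisting of powers of $p$, that serves both in Lemma~\ref{lem:aux} and in \eqref{eq:dlog} for the functions $a_i$. Let $R=\prod_pC_p\rho_p$, which is an integer, and let $\ell_i=\dlog a_i(R\xi)$. For $p\notin S$ we have $\ell\in\Z_p^N$ by \eqref{eq:dlog}. For $p\in S$, Lemma~\ref{lem:aux}(b) gives
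\[
\ell-\tau_p(R\xi)\ord_p(a)\in\Z_p^N,\qquad\tau_p(R\xi)\in p^{-1}\Z_p .
\]
So $\ell\in\Lambda(a)\otimes\Z_p$ for every $p$, that is, $\ell\in\Lambda(a)$. Finally, Lemma~\ref{lem:aux}(a) gives $|\ell_i|\ll R\rho_\infty H(a)^{\eps/4}\ll H(a)^{3\eps/4}$.
\qed
\end{reduction}

\begin{prop}\label{prop:sheaf}
Let $(P)$ be a generic sequence of rational points on a smooth projective variety $Y$ of positive dimension, and let $h$ be an ample height. If a line bundle $M$ admits a nonzero homomorphism to $\Omega_Y$, then $h_M(P)\le o(h(P))$.
\end{prop}

\begin{reduction}\label{red:lattice}
\emph{Proposition~\ref{prop:sheaf} $\Longrightarrow$ Proposition~\ref{prop:lattice}.}

\smallskip
The vectors with $\|\xi\|_p\le1$ for all $p$ form a lattice in $T_PY$. Suppose that its last successive minimum exceeds $e^{\delta h(P)}$ along a subsequence. By Mahler's transference theorem \cite[Chapter~VIII]{Ca}, there is then a nonzero covector $\sigma$ at $P$ with
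\[
\|\sigma\|_p\le1\quad\text{for all }p,\qquad\|\sigma\|_\infty\ll e^{-\delta h(P)} .
\]
Let $\pi\colon W\to Y$ be the bundle of lines in $\Omega_Y$, with tautological subbundle $M\subset\pi^*\Omega_Y$. The line through $\sigma$ is a point $Q\in W(\Q)$, and \eqref{eq:height} gives
\begin{equation}\label{eq:big}
h_M(Q)\ge\delta h(P)-O(1).
\end{equation}
If $A$ is sufficiently ample on $Y$, then $\pi^*A\otimes M^{-1}$ is ample on $W$. So \eqref{eq:big} also shows that $Q$ has ample height $O(h(P))$.

By Lemma~\ref{lem:generic} we may assume that $(Q)$ is generic in a subvariety of $W$ dominating $Y$. Let $Y'$ be a resolution of this subvariety. The sequence eventually lifts to $Y'(\Q)$, with height $O(h(P))$. As $Y'\to Y$ is dominant and the characteristic is zero, the pullback of $\Omega_Y$ injects into $\Omega_{Y'}$. Hence so does the pullback of $M$. Proposition~\ref{prop:sheaf} for $Y'$ now contradicts \eqref{eq:big}.
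\qed
\end{reduction}

It remains to prove Proposition~\ref{prop:sheaf} and to show that (D) implies (V). The difficulty in the proposition is that (V) concerns only the determinant of $\Omega_Y$. We shall show that if some subsheaf of $\Omega_Y$ has large height, then so does a line bundle of forms coming from the base of a fibration.

\section{Conclusion of the proofs}

\subsection*{Truncated counting functions}
The first lemma is a variant of the argument of \cite{V00}.

\begin{lem}\label{lem:trunc}
Assume \textup{(V)}. Let $(Z,B)$ be a log pair with an ample height $h$, and let $(Q)$ be a generic sequence in $Z(\Q)$. Then
\[
h_{K_Z+B}(Q)\le N^{(1)}(B,Q)+o(h(Q)).
\]
\end{lem}

\begin{proof}
Let $n=\dim Z$, let $f$ be a coordinate list, and put $a=f(Q)$. If the lemma fails, we may assume that
\begin{equation}\label{eq:fail}
h_{K_Z+B}(Q)-N^{(1)}(B,Q)\ge\eps h(a)
\end{equation}
for some $\eps>0$. Let $S$ consist of the primes occurring in $a$ that belong to the set $S_0$ of Lemma~\ref{lem:chart} or at which $Q$ meets $B$. Then $\sum_{p\in S}\log p\le N^{(1)}(B,Q)+O(1)$. Apply Lemma~\ref{lem:aux} with this $S$ and with $m>8(n+2)/\eps$. We obtain $Y$, $(P)$ and $\eta$.

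For a place $v$, choose a chart at $Q$ as in Lemma~\ref{lem:chart}. We estimate the form $\Theta=\theta_1\wedge\dots\wedge\theta_n\wedge\eta$ at $P$, using the norms of $Y$.
\begin{itemize}
\item Let $p\notin S$. Then all $t_i(Q)$ are integral at $p$, and those with $i\le s$ are units. By \eqref{eq:dlog}, $\|\theta_i\|_p\le C_p$ for all $i$. Hence $\|\Theta\|_p\le C_p\rho_p$.
\item Let $p\in S$. By Lemma~\ref{lem:aux}(b), $\theta_i=\lambda_i\tau_p+\theta_i'$ with $|\lambda_i|_p\le C_p$ and $\|\theta_i'\|_p\le C_p\rho_p$. Each nonzero term in the expansion of $\theta_1\wedge\dots\wedge\theta_n$ contains $\tau_p$ at most once. By Lemma~\ref{lem:aux}(c), $\|\Theta\|_p\le C_p\,p\,\rho_p^{n+1}$.
\item At infinity, parts (a) and (c) of Lemma~\ref{lem:aux} give $\|\Theta\|_\infty\le C_\infty\rho_\infty^{n+2}$.
\end{itemize}

Fix a nonzero rational $n$-form $\sigma$ on $Z$. Eventually $\sigma$ and $\sigma\wedge\eta$ are regular and nonzero at $Q$ and $P$ respectively. The coefficient of $\sigma$ with respect to $\theta_1\wedge\dots\wedge\theta_n$ has absolute value at most $C_v$ times the norm of $\sigma$ in $K_Z+B$. Applying \eqref{eq:height} to $\sigma$ and to $\sigma\wedge\eta$, we get
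\[
h_{K_Y}(P)\ge h_{K_Z+B}(Q)-N^{(1)}(B,Q)-\frac{8(n+2)}m\,h(a)-O(1).
\]
By (V), the left side is at most $o(h(a))$. This contradicts \eqref{eq:fail}.
\end{proof}

\subsection*{Fibrations}
We use weak toroidalization in the following form.

\begin{thm}[{\cite[Theorem~1.1]{ADK}}]\label{thm:ADK}
After projective birational modifications of the source and the target, a dominant morphism of projective varieties over $\Q$ becomes a toroidal morphism $\pi\colon(Y,B')\to(Z,B)$, where $Y$ and $Z$ are smooth and $B'$ and $B$ are simple normal crossings divisors.
\end{thm}

For such a morphism $\pi^{-1}(B)\subset B'$. In suitable local coordinates $\pi$ is a monomial map whose exponent matrix has full rank. Since the characteristic is zero, $\pi^*\Omega_Z(\log B)$ is a subbundle of $\Omega_Y(\log B')$.

\begin{lem}\label{lem:fib}
Assume \textup{(V)}. Let $Y$, $(P)$ and $h$ be as in Proposition~\ref{prop:sheaf}. Let $\pi\colon Y\dashrightarrow Z$ be a dominant rational map, with $l=\dim Z>0$. Let $M$ be a line bundle with a homomorphism $M\to\Omega_Y^l$ whose image at the generic point is $\pi^*\Omega_Z^l$. Then $h_M(P)\le o(h(P))$.
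\end{lem}

\begin{proof}
The hypothesis is preserved when we modify $Y$ and pull back $M$, and the conclusion is unchanged. So we may assume that $\pi$ is as in Theorem~\ref{thm:ADK}. The line bundle $\pi^*(K_Z+B)$ is a subbundle of $\Omega_Y^l(\log B')$. Since $M$ maps into it generically, it does so everywhere. Thus
\[
\pi^*(K_Z+B)=M+E
\]
with $E$ an effective divisor.

We claim that every component $F$ of $\pi^{-1}(B)$ occurs in $E$. Work at the generic point of $F$. Extend a local equation $u$ of $F$ to local coordinates, and put $\xi_1=u\,\partial/\partial u$. Let $z$ be a local equation of a component of $B$ containing $\pi(F)$. Then
\[
\pi^*\dlog z(\xi_1)\equiv\ord_F(\pi^*z)\pmod u,
\]
which is a unit. So $d\pi(\xi_1)$ is part of a basis of $\pi^*T_Z(-\log B)$. The logarithmic tangent map is surjective, so the rest of the basis lifts to sections $\xi_2,\dots,\xi_l$ of $T_Y(-\log B')$. If $\sigma$ is a local generator of $K_Z+B$, then $\pi^*\sigma(\xi_1,\dots,\xi_l)$ is a unit. On the other hand, the value of a regular $l$-form on $\xi_1,\dots,\xi_l$ is divisible by $u$. Hence $\pi^*\sigma$ has a pole along $F$ and is not in the image of $M$. This proves the claim.

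It follows that, outside a fixed finite set of primes, $P$ meets $E$ wherever $\pi(P)$ meets $B$. Eventually $P\notin E$, so $h_E(P)\ge N^{(1)}(B,\pi(P))-O(1)$. Therefore
\[
h_M(P)\le h_{K_Z+B}(\pi(P))-N^{(1)}(B,\pi(P))+O(1).
\]
The sequence $(\pi(P))$ is generic in $Z$ and has height $O(h(P))$. Now apply Lemma~\ref{lem:trunc}.
\end{proof}

\subsection*{Foliations}
Let $Y$ be a smooth complex projective variety. A class $\alpha\in N_1(Y)_{\mathbb R}$ is \emph{movable} if $\alpha\cdot E\ge0$ for every effective divisor $E$. The slope of a torsion-free sheaf $\mathcal E$ is $\mu(\mathcal E)=\alpha\cdot c_1(\mathcal E)/\operatorname{rk}\mathcal E$. Harder--Narasimhan filtrations for this slope exist and are unique, and $\mu_{\min}$ is additive on tensor products modulo torsion; see \cite{GKP} and \cite[\S2]{CP}. A \emph{foliation} is a saturated subsheaf of $T_Y$ closed under the Lie bracket. The following theorem extends a criterion of Bogomolov and McQuillan.

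\begin{thm}[{\cite[Theorem~1.1]{CP}}]\label{thm:CP}
If $\cF\subset T_Y$ is a foliation with $\mu_{\min}(\cF)>0$ for some movable class, then the leaves of $\cF$ are algebraic.
\end{thm}

\begin{proof}[Proof of Proposition~\ref{prop:sheaf}]
Suppose that $h_M(P)\ge\eps h(P)$ along a subsequence, for some $\eps>0$. The variety $Y$ is smooth and has a rational point, so it is geometrically irreducible.

We first construct a movable class. Write $h=h_A$. For a line bundle $G$ on $Y_{\overline\Q}$, the ratio $h_G(P)/h(P)$ is eventually bounded. It tends to $0$ if $G$ is numerically trivial, since $A+kG$ is then ample for every $k\in\Z$. The group $N^1(Y_{\overline\Q})=N^1(Y_\C)$ has finite rank. So, after passing to a subsequence, the formula
\[
\alpha\cdot G=\lim\frac{h_G(P)}{h(P)}
\]
defines a class $\alpha\in N_1(Y_\C)_{\mathbb R}$. It is nonnegative on effective divisors over $\overline\Q$, because the sequence eventually avoids each of them. Every effective divisor over $\C$ is numerically equivalent to one over $\overline\Q$, so $\alpha$ is movable. Since the points $P$ are rational, $\alpha$ is invariant under $\operatorname{Aut}(\C)$.

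Let $\cF$ be the term of the Harder--Narasimhan filtration of $T=T_{Y_\C}$ that collects all the positive slopes; we allow $\cF=0$. Put $\cQ=T/\cF$. There is a nonzero map $T\to M^{-1}$, and $\alpha\cdot M>0$. Hence the smallest slope of $T$ is negative. It follows that $\cQ$ has rank $l>0$ and that
\begin{equation}\label{eq:neg}
\mu_{\max}(\cQ)\le0,\qquad\alpha\cdot c_1(\cQ)<0 .
\end{equation}

We claim that $\cF$ is generically the kernel of $d\pi$ for a dominant rational map $\pi\colon Y\dashrightarrow Z$ defined over $\Q$. If $\cF=0$, take the identity. Otherwise, the Lie bracket induces an $\cO$-linear map $\cF\otimes\cF\to\cQ$. This map vanishes, since $2\mu_{\min}(\cF)>0\ge\mu_{\max}(\cQ)$. Thus $\cF$ is a foliation, and its leaves are algebraic by Theorem~\ref{thm:CP}. Let $\pi$ be the rational map to the Chow variety that sends a general point to the closure of its leaf, and let $Z$ be the closure of its image. By uniqueness of the filtration, $\cF$ is invariant under $\operatorname{Aut}(\C)$. Hence so is the graph of $\pi$, which is therefore defined over $\Q$. This proves the claim.

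We have $\dim Z=l$. Let $M'\subset\Omega_Y^l$ be the saturated subsheaf that agrees generically with $\pi^*\Omega_Z^l$. It is reflexive of rank one, hence invertible. The natural map $\det(\cQ^\vee)\to\Omega^l_{Y_\C}$ is nonzero and factors through $M'$. By \eqref{eq:neg},
\[
\lim\frac{h_{M'}(P)}{h(P)}=\alpha\cdot M'\ge-\alpha\cdot c_1(\cQ)>0 .
\]
This contradicts Lemma~\ref{lem:fib}.
\end{proof}

\subsection*{Proof of Theorems~\ref{thm:taut} and~\ref{thm:der}}
Assume (V). Proposition~\ref{prop:sheaf} has just been proved, and Reductions~\ref{red:lattice} and~\ref{red:rat} give Proposition~\ref{prop:rat}. Theorem~\ref{thm:taut} follows by Reductions~\ref{red:alg} and~\ref{red:taut}, and statement (D) follows by Reduction~\ref{red:psi}.

Conversely, assume (D), and suppose that (V) fails for $Y$, $A$ and $\eps$. Then $n=\dim Y>0$, and there is a generic sequence $(P)$ in $Y(\Q)$ with $h_{K_Y}(P)>\eps h_A(P)$. Let $f$ be a coordinate list for $(Y,\emptyset)$, let $X\subset\Gm^N$ be the closure of its image, and put $a=f(P)$.

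The coordinates of $a$ need not be multiplicatively independent, but a translation makes them so. Among the first $2N$ primes there are $N$, say $q_1,\dots,q_N$, that are linearly independent in $\Q^\times\otimes\Q$ modulo the span of the $a_i$. Then $qa=(q_ia_i)_i$ has multiplicatively independent coordinates. We may assume that $q$ is constant along the sequence.

Apply (D) to $qX$ with a small exponent $\delta$. Translation preserves logarithmic coordinates. So, eventually, $T_PY$ has a basis $\xi_1,\dots,\xi_n$ with
\[
\dlog f_i(\xi_k)=\sum_p\frac{\ord_p(q_ia_i)}p\,\psi_k(p),\qquad\|\psi_k\|\ll H(a)^\delta .
\]
This number has $p$-adic absolute value at most $p$, and at most $1$ unless $p$ occurs in $q_ia_i$. In the charts of Lemma~\ref{lem:chart} we therefore have $|dt_i(\xi_k)|_p\le C_p$ for all $p$, and $|dt_i(\xi_k)|_\infty\ll h(a)H(a)^\delta$. Applying \eqref{eq:height} to the line bundle $K_Y^{-1}$ gives
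\[
h_{K_Y}(P)=\sum_v\log\|\xi_1\wedge\dots\wedge\xi_n\|_v+O(1)\le n\delta\,h(a)+O(\log h(a)).
\]
Since $h(a)=O(h_A(P))$, this is a contradiction for small $\delta$.
\qed

\end{document}
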